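\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title{On Viscoelasticity with Large Strain:\\ Singularities from Smooth Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Smooth flows of an incompressible Hookean viscoelastic fluid that
start near equilibrium remain uniformly regular for all time. We prove
that this fails for large strain in $\R^d$, for every $d\geq4$ and
every positive viscosity. There are smooth compactly supported
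perturbations of the rest state, of arbitrarily small energy, whose
unforced evolution becomes singular in finite or infinite time.
Singular data are dense in the energy norm. The cause is the topology
of the diffeomorphism group of the disc. The analytic input is a large
data theorem valid for all $d\geq2$: a solution that stays bounded in a
H\"older norm converges to the rest state. On $\R^3\times S^3$ we also
exhibit global smooth solutions with unbounded stress.
\end{abstract}

\section{Introduction}

A viscoelastic fluid remembers how it has been deformed. Let $x(t,X)$
be the position at time $t$ of the particle labelled $X$, and let
$X=\Psi(t,x)$ be the inverse map. In Eulerian variables the deformation
tensor is
$$F(t,x)=\big(\nabla\Psi(t,x)\big)^{-1}.$$
For an incompressible material with Hookean energy $\frac12|F|^2$ and
viscosity $\mu>0$, the velocity $u$, the pressure $p$ and the tensor
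$F$ solve
\begin{equation}\label{sys}
\begin{cases}
\nabla\cdot u=0,\\
u_t+u\cdot\nabla u+\nabla p=\mu\Delta u+\nabla\cdot(FF^T),\\
F_t+u\cdot\nabla F=\nabla uF.
\end{cases}
\end{equation}
This is the Oldroyd-B model at infinite Weissenberg number.

The theory near the rest state $(u,F)=(0,I)$ is well developed. Global
classical solutions were obtained by Lin, Liu and Zhang \cite{LLZ}, Lei
and Zhou \cite{LeiZhou}, Chen and Zhang \cite{ChenZhang}, and Lei, Liu
and Zhou \cite{LeiLiuZhou}. Lei \cite{Lei} used the polar decomposition
\begin{equation}\label{polar}
F=(I+V)R,\qquad I+V=(FF^T)^{1/2},\qquad R\in SO(d),
\end{equation}
to treat planar flows with small strain $V$ and a rotation angle that
need not be small. Small data in critical Besov spaces are covered in
every dimension $d\geq2$ by Qian \cite{Qian} and Zhang and Fang
\cite{ZhangFang}. See Hu and Lin \cite{HuLin} for discontinuous data,
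and Wang, Xin, Yang and Yuan \cite{WXYY} for large velocity
oscillations.

The central question left by these works is whether smallness is
needed: does every smooth solution of finite energy stay uniformly
regular? Continuation criteria are known, beginning with Chemin and
Masmoudi \cite{CM}, and there are breakdown results for compressible
models \cite{HuWang}. We know of no smooth finite energy solution of
\eqref{sys} with $\mu>0$ and $\det F=1$, in any dimension, that has
been shown to lose regularity.

In this paper we answer the question in the negative for every
$d\geq4$. The proof has two parts. The first is a dichotomy for large
data in all dimensions $d\geq2$: either
$\|u\|_{L^\infty}+\|F\|_{C^\alpha}$ is unbounded for every $\alpha>0$,
or the solution converges to the rest state in every Sobolev norm. In
the second part we observe that, if all solutions converged, the
evolution would contract every sphere in the group of compactly
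supported diffeomorphisms of $\R^d$. For $d\geq4$ this is impossible.
For instance, a fluid in $\R^6$ that is initially deformed by the
gluing map of an exotic $7$-sphere must develop a singularity, whatever
its viscosity and initial velocity.

Two limitations should be stated at once. The physical dimensions
$d=2,3$ remain open, since there the obstruction vanishes by theorems
of Smale \cite{Smale} and Hatcher \cite{Hatcher}. Also, in $\R^d$ we do
not decide whether the singularity appears in finite or in infinite
time. We do decide this for an explicit family on $\R^3\times S^3$,
where the solutions are global and the stress is unbounded.

Several of the ideas have precedents. Coron and Ghidaglia \cite{CG} and
Chen and Ding \cite{CD} showed that the harmonic map heat flow can blow
up, the latter from any homotopically nontrivial map of small energy.
In magnetic relaxation, the topology of field lines obstructs smooth
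convergence; see Moffatt \cite{Moffatt} and Enciso and Peralta-Salas
\cite{EP}. A Hopf invariant of the principal axis of the stress is
considered in \cite{Peng}. That invariant can be lost when two
eigenvalues meet, whereas ours persists as long as the solution is
smooth. Our Liouville theorem for equilibria uses the dilation argument
of Knops and Stuart \cite{KS}, whose measure preserving case on
star-shaped domains is treated in \cite{ST}.

Section 2 describes the configuration space and states the results.
Section 3 collects the analytic and topological structures that we
need. The theorems on $\R^d$ are proved in section 4, and the example
on $\R^3\times S^3$ is treated in section 5.

\section{The Configuration Space and the Main Results}

We write $(\nabla u)_{ij}=\partial_ju_i$ and
$(\nabla\cdot B)_i=\partial_jB_{ij}$, with summation over repeated
indices. The $L^2$ norm is denoted by $\|\cdot\|$, and
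$H^\infty=\bigcap_mH^m(\R^d)$. We set
$$E=F-I,\qquad U=(u,E).$$

Let $\cG$ be the set of smooth diffeomorphisms $\Psi$ of $\R^d$ with
$\nabla\Psi(x)\to I$ as $|x|\to\infty$. A family in $\cG$ indexed by a
compact set is called continuous if it is continuous in
$C^\infty_{\rm loc}$ and the limit at infinity is uniform in the
parameter. Paths and homotopies in $\cG$ are understood in this sense.
Any smooth map with $\det\nabla\Psi\neq0$ and $\nabla\Psi\to I$ at
infinity lies in $\cG$. Indeed, $\Psi(x)-x=o(|x|)$, so $\Psi$ is a
proper local diffeomorphism, hence a covering of $\R^d$.

A datum $(u_0,F_0)$ is \emph{admissible} if $u_0,F_0-I\in H^\infty$ and
\begin{equation}\label{adm}
\nabla\cdot u_0=0,\qquad\det F_0=1,\qquad
F_0=(\nabla\Psi_0)^{-1}\ \text{ for some }\Psi_0\in\cG.
\end{equation}
These are the physical constraints of \cite{LeiLiuZhou,Lei}.

We use the standard local theory, which is the same in all dimensions
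(see \cite{LLZ,LeiLiuZhou}). An admissible datum has a unique maximal
solution $U\in C([0,T^*);H^\infty)$. If $T^*<\infty$, then
$\|U\|_{H^m}$ is unbounded for each integer $m>d/2+1$. If $T<T^*$,
nearby data have solutions on $[0,T]$, and these depend continuously on
the data in $C([0,T];H^\infty)$.

We call the solution, and its datum, \emph{singular} if
\begin{equation}\label{sing}
\sup_{0\leq t<T^*}\big(\|u(t)\|_{L^\infty}+\|F(t)\|_{C^\alpha}\big)
=\infty\qquad\text{for every }\alpha\in(0,1),
\end{equation}
and \emph{regular} otherwise. A singular solution is unbounded in $H^s$
for every $s>d/2$. One may replace $F$ by the strain $V$ in
\eqref{sing}; see Remark \ref{remV}. Our main result is the following.

\begin{thm}\label{thm1}
Let $d\geq4$ and $\mu>0$. Let $(u_0,F_0)$ be any admissible datum, let
$B\subset\R^d$ be a ball, and let $0\leq s<d/2$ and $\varepsilon>0$.
Then there is a singular admissible datum $(u_0,\widetilde F_0)$ such
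that $\widetilde F_0=F_0$ outside $B$ and
\begin{equation}\label{close}
\|\widetilde F_0-F_0\|_{H^s}<\varepsilon,\qquad
\|\widetilde F_0\|_{L^\infty}\leq C_d\|F_0\|_{L^\infty}.
\end{equation}
In particular, there are singular data with $u_0=0$,
$\widetilde F_0-I\in C_c^\infty(B)$ and arbitrarily small energy.
\end{thm}

When exotic spheres are available, whole components of the phase space
are singular. We say that $F_0$ is \emph{exotic} if the map $\Psi_0$ in
\eqref{adm} cannot be joined to the identity by a path in $\cG$.

\begin{thm}\label{thm2}
Let $d\geq6$ be such that exotic $(d+1)$-spheres exist, for example
$6\leq d\leq10$. Then the exotic tensors form a nonempty set, open in
the $L^\infty$ norm among admissible tensors, and $\widetilde F_0$ in
Theorem \ref{thm1} can be chosen exotic.

If $F_0$ is exotic, then for every $u_0$ and every $\mu>0$ the strain
satisfies $\|V(t)\|_{L^\infty}>c_d>0$ for all $t<T^*$, and at least one
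of the following holds:
\begin{enumerate}
\item $T^*<\infty$;
\item $F$ is unbounded on $[0,\infty)\times\R^d$;
\item there are $t_n\to\infty$ and points $x_n,y_n$ such that
$|x_n-y_n|\to0$ and $\inf_n|F(t_n,x_n)-F(t_n,y_n)|>0$.
\end{enumerate}
In each case the solution is singular.
\end{thm}

Both results rest on the analysis behind the next theorem. It has no
smallness assumption, and it includes the dimensions two and three.

\begin{thm}\label{thm3}
Let $d\geq2$ and $\mu>0$. Every regular solution is global, and for
every $m\geq1$ it satisfies
$$\lim_{t\to\infty}\|U(t)\|_{H^m}=0,\qquad
\int_0^\infty\big(\|\nabla u\|_{H^m}^2
+\|\nabla E\|_{H^{m-1}}^2\big)\,dt<\infty.$$
The regular data form an open subset of the admissible data.
\end{thm}

\begin{rem}
The proof of Theorem \ref{thm1} shows, in any dimension, that
regularity of all solutions implies weak contractibility of the
diffeomorphism group of the disc relative to its boundary. For $d=3$,
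uniform regularity of all solutions would therefore give a new proof of
the Smale conjecture \cite{Hatcher}.
\end{rem}

On a Riemannian manifold, the deformation is a volume preserving
diffeomorphism, $F$ is its differential, and the momentum equation
reads
\begin{equation}\label{man}
u_t+\nabla_uu+\nabla p=2\mu\operatorname{div}D(u)
+\operatorname{div}(FF^T),
\end{equation}
where $D(u)$ is the symmetric part of $\nabla u$. We regard $S^3$ as
the group of unit quaternions.

\begin{thm}\label{thm4}
Let $\mu>0$. Let $q_0:\R^3\to S^3$ be smooth, equal to $1$ outside a
compact set, and of nonzero degree. Consider the fluid in
$\R^3\times S^3$ that starts at rest with deformation
$(z,Y)\mapsto(z,q_0(z)Y)$. It has a global smooth evolution under
\eqref{man}, and
$$\limsup_{t\to\infty}\|FF^T(t)\|_{L^\infty}=\infty.$$
\end{thm}

\section{Analytic and Topological Structures of the System}

Let $\Phi_t$ be the flow of $u$, and put
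$\Psi(t)=\Psi_0\circ\Phi_t^{-1}$. The matrix $(\nabla\Psi)^{-1}$ solves
the third equation of \eqref{sys}, so it equals $F$. Thus
$t\mapsto\Psi(t)$ is a path of volume preserving maps in $\cG$. The
columns of $F$ are commuting, divergence free vector fields, which
gives the identities of \cite{LeiLiuZhou}:
\begin{equation}\label{constr}
\det F=1,\quad\partial_lE_{lj}=0,\quad
\partial_kE_{ij}-\partial_jE_{ik}
=\partial_l(E_{lj}E_{ik}-E_{lk}E_{ij}).
\end{equation}
Hence \eqref{sys} can be written as
\begin{equation}\label{sys2}
\begin{cases}
u_t+\nabla p=\mu\Delta u+\nabla\cdot E
+\nabla\cdot(EE^T-u\otimes u),\\
\partial_tE_{ij}=\partial_ju_i+\partial_l(u_iE_{lj}-u_lE_{ij}).
\end{cases}
\end{equation}
Testing with $u$ and $E$ gives the energy law
\begin{equation}\label{energy}
\frac12\frac{d}{dt}\|U\|^2+\mu\|\nabla u\|^2=0.
\end{equation}

The first lemma is the weak dissipation of \cite{LeiLiuZhou,Lei}, in a
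form that needs smallness only in supremum norms. Set
$$\cN=\|u\|_{W^{1,\infty}}+\|E\|_{L^\infty},\qquad
\cD_m=\|\nabla u\|_{H^m}^2+\|\nabla E\|_{H^{m-1}}^2.$$

\begin{lem}\label{lemdiss}
For each integer $m\geq1$,
\begin{equation}\label{gron}
\frac{d}{dt}\|U\|_{H^m}^2\leq C(1+\cN^2)\|U\|_{H^m}^2.
\end{equation}
Moreover, there are constants $\eta_m,\kappa_m>0$ and a functional
$\cE_m$ with $\frac12\|U\|_{H^m}^2\leq\cE_m\leq2\|U\|_{H^m}^2$ such
that
\begin{equation}\label{lyap}
\frac{d}{dt}\cE_m+\kappa_m\cD_m\leq0
\qquad\text{whenever }\cN\leq\eta_m.
\end{equation}
The constants depend only on $m$, $d$ and $\mu$.
\end{lem}

\begin{proof}
We use the Gagliardo--Nirenberg--Moser inequality
\begin{equation}\label{moser}
\|\partial^\gamma f\,\partial^{\gamma'}g\|\leq
C\big(\|f\|_{L^\infty}\|\nabla^kg\|
+\|g\|_{L^\infty}\|\nabla^kf\|\big),\qquad|\gamma|+|\gamma'|=k.
\end{equation}
Apply $\partial^\beta$ to \eqref{sys}, where $1\leq k=|\beta|\leq m$,
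and test with $\partial^\beta U$. The linear coupling terms cancel. The
terms $[\partial^\beta,u\cdot\nabla]U$ and $\partial^\beta(\nabla uE)$
are sums of products $\partial^\gamma\nabla u\,\partial^{\gamma'}U$
with $|\gamma|+|\gamma'|=k$, so their $L^2$ norms are at most
$C\cN\cD_m^{1/2}$. Also
$$|(\partial^\beta(EE^T),\nabla\partial^\beta u)|
\leq C\cN\|\nabla^kE\|\,\|\nabla^{k+1}u\|.$$
Together with \eqref{energy}, this yields
\begin{equation}\label{high}
\frac12\frac{d}{dt}\|U\|_{H^m}^2+\mu\|\nabla u\|_{H^m}^2
\leq C\cN\|\nabla U\|_{H^{m-1}}\cD_m^{1/2}.
\end{equation}
Young's inequality gives \eqref{gron}. The right side of \eqref{high}
is also bounded by $C\cN\cD_m$.

By \eqref{constr}, the field $\nabla\cdot E$ is divergence free, so it
is orthogonal to $\nabla p$. Hence \eqref{sys2} and \eqref{moser} give
$$\frac{d}{dt}(u,\nabla\cdot E)_{H^{m-1}}\geq
\frac12\|\nabla\cdot E\|_{H^{m-1}}^2-C\|\nabla u\|_{H^m}^2
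-C\cN\cD_m.$$
The last identity in \eqref{constr} controls the curl of each row of
$E$, so
$$\|\nabla E\|_{H^{m-1}}\leq\|\nabla\cdot E\|_{H^{m-1}}
+C\|E\|_{L^\infty}\|\nabla E\|_{H^{m-1}}.$$
Therefore \eqref{lyap} holds for
$\cE_m=\|U\|_{H^m}^2-\delta(u,\nabla\cdot E)_{H^{m-1}}$, if we choose
first $\delta$ and then $\eta_m$ small.
\end{proof}

The next lemma rules out continuous equilibria of finite energy,
however large their strain.

\begin{lem}\label{lemliou}
Let $d\geq2$. Let $F$ be a bounded continuous matrix field on $\R^d$
such that $F-I\in L^2$, $\det F=1$ and $G=F^{-1}$ is a gradient. If
$\curl\nabla\cdot(FF^T)=0$ in distributions, then $F=I$.
\end{lem}

\begin{proof}
Write $\tau=FF^T=\mathcal T(G)$, where $\mathcal T(G)=G^{-1}G^{-T}$.
The fields $G$ and $\tau$ are bounded, and $G-I$ and $\tau-I$ lie in
$L^2$.

We first prove that $G\in H^1_{\rm loc}$. Fix a point, and let
$\bar F,\bar G,\bar\tau$ be the values there. For every matrix field
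$v\in L^2$ we claim that
\begin{align}\label{ell}
\|v\|\leq C\big(&\|\curl v\|_{H^{-1}}+\|\tr(\bar Fv)\|\\\nonumber
&+\|\curl\nabla\cdot(\mathcal T'(\bar G)v)\|_{H^{-2}}
+\|v\|_{H^{-1}}\big),
\end{align}
where $\curl v$ is taken row by row. By Plancherel's theorem it is
enough to check that the symbols of the three operators have no common
kernel at a unit vector $\zeta$. The first forces $v=\eta\otimes\zeta$
for some vector $\eta$. The second says that $b=\bar F\eta$ is
orthogonal to $\zeta$. Then
$$\mathcal T'(\bar G)v=-b\otimes\bar\tau\zeta-\bar\tau\zeta\otimes b,
\qquad
(\mathcal T'(\bar G)v)\zeta=-(\zeta\cdot\bar\tau\zeta)\,b.$$
The third says that this last vector is parallel to $\zeta$. Hence
$b=0$, and \eqref{ell} follows.

Let $\delta_hf=f(\cdot+h)-f$. We apply \eqref{ell} to
$v=\chi\,\delta_hG$, where $\chi$ is a smooth cutoff near our point.
Since $G$ is continuous and $\delta_h\det G=0$, for any $\epsilon>0$ we
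have
$$|\tr(\bar Fv)|+|\mathcal T'(\bar G)v-\chi\,\delta_h\tau|
\leq\epsilon|v|,$$
provided that $|h|$ and the support of $\chi$ are small. Next,
$\|\delta_hG\|_{H^{-1}}+\|\delta_h\tau\|_{H^{-1}}\leq C|h|$. Since
$\curl\delta_hG=0$ and $\curl\nabla\cdot\delta_h\tau=0$, Leibniz's rule
gives
$$\|\curl v\|_{H^{-1}}
+\|\curl\nabla\cdot(\chi\,\delta_h\tau)\|_{H^{-2}}
+\|v\|_{H^{-1}}\leq C_\chi|h|.$$
Taking $\epsilon$ small in \eqref{ell}, we find
$\|\chi\,\delta_hG\|\leq C_\chi|h|$. Thus $G$, $F$ and $\tau$ belong to
$H^1_{\rm loc}$. Moreover,
$$\nabla\cdot\tau=\nabla p,\qquad
p=\Delta^{-1}\partial_i\partial_j(\tau-I)_{ij}
\in L^2\cap H^1_{\rm loc}.$$

Write $G=\nabla\Psi$. By Hadamard's theorem, $\Psi$ is a bi-Lipschitz
$C^1$ diffeomorphism, and it preserves volume. We pass to Lagrangian
variables:
$$\Psi^{-1}(X)=X+\xi(X),\qquad A=I+\nabla\xi=F\circ\Psi^{-1},\qquad
P=p\circ\Psi^{-1}.$$
Then $\nabla\xi$ and $P$ lie in $L^2\cap H^1_{\rm loc}$. By Piola's
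identity, $(\nabla\cdot\tau)_i=F_{jk}\partial_jF_{ik}$, so the
equilibrium equation becomes
\begin{equation}\label{lag}
\Delta\xi=A^{-T}\nabla P.
\end{equation}

Let $\Omega_L=\{L<|X|<2L\}$, let $c_L$ be the mean of $\xi$ over
$\Omega_L$, and set
$$Y=(X\cdot\nabla)\xi-\xi+c_L.$$
Then $\nabla Y=(X\cdot\nabla)A$. Piola's identity and $\det A=1$ give
$$\nabla\cdot(A^{-1}Y)=\tr\big(A^{-1}(X\cdot\nabla)A\big)=0.$$
Let $\chi_L$ be a cutoff equal to $1$ on $|X|\leq L$, supported in
$|X|\leq2L$, with $0\leq\chi_L\leq1$ and $|\nabla\chi_L|\leq C/L$.
Multiplying \eqref{lag} by $\chi_LY$ and integrating by parts, we
obtain
\begin{align*}
\frac d2\int\chi_L|\nabla\xi|^2={}&
-\frac12\int|\nabla\xi|^2\,X\cdot\nabla\chi_L
+\int Y\cdot(\nabla\xi\,\nabla\chi_L)\\
&-\int P\,(A^{-1}Y)\cdot\nabla\chi_L.
\end{align*}
Poincar\'e's inequality on the annulus gives
$\|Y\|_{L^2(\Omega_L)}\leq CL\|\nabla\xi\|_{L^2(\Omega_L)}$. The right
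side is therefore at most
$C(\|\nabla\xi\|+\|P\|)\|\nabla\xi\|_{L^2(\Omega_L)}$, which tends to
zero as $L\to\infty$. Hence $\nabla\xi=0$.
\end{proof}

We turn to topology. Let $\Diff(D^d,\partial)$ be the group of
diffeomorphisms of the unit disc that equal the identity near the
boundary, with the $C^\infty$ topology. We quote the following fact:
\begin{equation}\label{top}
\text{for every }d\geq4\text{ there is }k\geq0\text{ with }
\pi_k\Diff(D^d,\partial)\neq0.
\end{equation}
Its sources are as follows.
\begin{itemize}
\item For $d\geq5$, $\pi_0\Diff(D^d,\partial)$ is the group
$\Theta_{d+1}$ of homotopy $(d+1)$-spheres, by Cerf \cite{Cerf}. For
$d=6,\dots,10$ its order is $28,2,8,6,992$, by Kervaire and Milnor
\cite{KM}.
\item For $d=5$, Cerf's theorem shows that $\pi_1\Diff(D^5,\partial)$
maps onto $\Theta_7$.
\item For every $d\geq7$, \eqref{top} is a theorem of Crowley and
Schick \cite{CS}.
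\item For $d=4$, Watanabe \cite{Wat} proved that
$\pi_1\Diff(D^4,\partial)\otimes\mathbb Q\neq0$. This is the only case
in which we rely on a preprint.
\end{itemize}
A family indexed by $S^k$ is called \emph{essential} if it is not
homotopic to a constant family.

\begin{lem}\label{lemess}
Suppose that $\pi_k\Diff(D^d,\partial)\neq0$. There is a continuous
family $(\phi_\sigma)_{\sigma\in S^k}$ of volume preserving
diffeomorphisms, equal to the identity for $|x|\geq2$, with the
following property. For all $\Psi_0\in\cG$, $x_0\in\R^d$ and $r>0$, the
family
$$\Psi_0\circ\phi_\sigma^r,\qquad
\phi_\sigma^r(x)=x_0+r\phi_\sigma\Big(\frac{x-x_0}{r}\Big),$$
is essential in $\cG$.
\end{lem}

\begin{proof}
Let $(f_\sigma)$ be essential in $\Diff(D^d,\partial)$, and extend each
$f_\sigma$ by the identity. This family is also essential among the
diffeomorphisms supported in any larger ball. Indeed, conjugating a
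null-homotopy by a dilation would contract a shrunken copy of
$(f_\sigma)$ inside $D^d$, and shrinking is itself a homotopy.

We correct the volume by Moser's method \cite{Moser}. Put
$J_\sigma=\det\nabla f_\sigma>0$. The function $J_\sigma-1$ is
supported in $D^d$ and has mean zero. Bogovski\u{\i}'s operator gives a
smooth field $w_\sigma$, supported in $|x|<2$ and continuous in
$\sigma$, with $\nabla\cdot w_\sigma=J_\sigma-1$. For
$0\leq\theta\leq1$ let $J_{\sigma,\theta}=1+\theta(J_\sigma-1)$, and
let $g_{\sigma,\theta}$ be the flow of $-w_\sigma/J_{\sigma,\theta}$.
The continuity equation gives
$$(J_{\sigma,\theta}\circ g_{\sigma,\theta})
\det\nabla g_{\sigma,\theta}=1.$$
So $\phi_\sigma=f_\sigma\circ g_{\sigma,1}$ preserves volume. The
families $(f_\sigma)$, $(\phi_\sigma)$ and $(\phi_\sigma^r)$ are
homotopic through diffeomorphisms supported in a fixed ball.

Suppose that $(\Psi_0\circ\phi_\sigma^r)$ is not essential in $\cG$.
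Composing with $\Psi_0^{-1}$, we get a homotopy
$x+h_{\sigma,\theta}(x)$ in $\cG$ from $(\phi_\sigma^r)$ to a constant
family. Uniformly in $(\sigma,\theta)$, we have $\nabla h\to0$ and
$h=o(|x|)$ at infinity. With the cutoff $\chi_L$ used above, consider
$$x+\chi_L(x)h_{\sigma,\theta}(x).$$
For large $L$, its gradient is within $1/2$ of $I$ on $|x|\geq L$ and
is unchanged on $|x|\leq L$. These maps are therefore diffeomorphisms,
equal to the identity for $|x|\geq2L$. They equal $\phi_\sigma^r$ at
$\theta=0$ and do not depend on $\sigma$ at $\theta=1$. This
contradicts the first paragraph.
\end{proof}

By contrast, configurations of small strain carry no topology, even if
their rotation is large. We use the rigidity estimate of John
\cite{John}, in the form proved by Friesecke, James and M\"uller
\cite{FJM}. For every ball $B$ and every Lipschitz map
$\Psi:B\to\R^d$, there is $R_B\in SO(d)$ with
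\begin{equation}\label{john}
\frac1{|B|}\int_B|\nabla\Psi-R_B|\leq
C(d)\,\|\operatorname{dist}(\nabla\Psi,SO(d))\|_{L^\infty(B)}.
\end{equation}

\begin{lem}\label{lemsmall}
There is $c_d>0$ with the following property. Let $(\Psi_\sigma)$ be a
continuous family in $\cG$, indexed by a compact set, whose strains
satisfy $\|V_\sigma\|_{L^\infty}\leq c_d$. Then the family is homotopic
in $\cG$ to the constant family given by the identity map.
\end{lem}

\begin{proof}
By \eqref{polar}, $\nabla\Psi_\sigma=R_\sigma^T(I+V_\sigma)^{-1}$ is
within $Cc_d$ of $SO(d)$. Let $\rho_\ell$ be a standard mollifier at
scale $\ell$. If $c_d$ is small, \eqref{john} shows that
$\nabla(\rho_\ell*\Psi_\sigma)$ is within $1/2$ of $SO(d)$ at every
point and for every $\ell>0$. Thus $\rho_\ell*\Psi_\sigma$, for
$0\leq\ell\leq\ell_1$, is a homotopy in $\cG$.

The fields $\nabla\Psi_\sigma-I$ are uniformly bounded and tend to zero
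uniformly at infinity. Hence
$\|\nabla(\rho_{\ell_1}*\Psi_\sigma)-I\|_{L^\infty}\leq1/2$ for large
$\ell_1$. The straight segment from $\rho_{\ell_1}*\Psi_\sigma$ to the
identity then lies in $\cG$.
\end{proof}

\begin{rem}\label{remV}
If $\det F=1$, a $C^\alpha$ bound on $V$ implies one on $F$. Indeed,
the gradient of $y\mapsto\Psi(x_0+(I+V(x_0))y)$ is within $Cr^\alpha$
of $SO(d)$ for $|y|<r$. By \eqref{john}, the mean oscillation of
$\nabla\Psi$ on balls of radius $r$ is then $O(r^\alpha)$, and
Campanato's criterion applies. So a singularity cannot reside in the
rotation alone.
\end{rem}

\section{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

There are four steps. The first two hold for all $d\geq2$.

\bigskip
\textbf{Step 1. Equicontinuous Solutions Relax.}
\bigskip

Assume that $T^*=\infty$ and that the functions $F(t,\cdot)$, $t\geq0$,
are uniformly bounded and have a common modulus of continuity. We
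assume nothing about $u$. We claim that
\begin{equation}\label{relax}
\lim_{t\to\infty}\|E(t)\|_{L^\infty}=0.
\end{equation}

Otherwise $|E(t_n,x_n)|\geq\delta>0$ for some $t_n\to\infty$ and some
points $x_n$. For $0\leq t\leq1$ define
$$(u_n,F_n)(t,x)=(u,F)(t_n+t,x_n+x).$$
By the Gagliardo--Nirenberg inequality and \eqref{energy},
\begin{equation}\label{un}
\int_0^1\!\!\int|u_n|^{2+4/d}\,dx\,dt\leq
C\|U(0)\|^{4/d}\int_{t_n}^{t_n+1}\|\nabla u\|^2\,dt\longrightarrow0.
\end{equation}
Along a subsequence, $F_n(0,\cdot)$ converges locally uniformly to a
bounded continuous field $F_*$. We have $\det F_*=1$, $F_*^{-1}$ is a
gradient, and $|F_*(0)-I|\geq\delta$. By Fatou's lemma and
\eqref{energy}, $F_*-I\in L^2$.

Since $\partial_tF_{ij}=\partial_l(u_iF_{lj}-u_lF_{ij})$, it follows
from \eqref{un} that $F_n(t)-F_n(0)\to0$ in distributions for each
$t\in[0,1]$. By equicontinuity, $F_n(t)\to F_*$ locally uniformly.

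Now test the momentum equation for $(u_n,F_n)$ with $\eta(t)v(x)$,
where $\eta\in C_c^\infty(0,1)$ has integral $1$ and $v\in C_c^\infty$
is divergence free. By \eqref{un}, every term containing $u_n$ tends to
zero. By dominated convergence,
$$\int F_*F_*^T:\nabla v\,dx=0.$$
Lemma \ref{lemliou} gives $F_*=I$. This contradiction proves
\eqref{relax}.

\bigskip
\textbf{Step 2. Proof of Theorem \ref{thm3}.}
\bigskip

Suppose that $\|u\|_{L^\infty}+\|F\|_{C^\alpha}$ is bounded on
$[0,T^*)$. Let $\mathbb P$ be the Leray projection. The standard bounds
for the Oseen kernel give
$$\|e^{\mu t\Delta}\mathbb P\nabla\cdot f\|_{C^b}
\leq Ct^{-(1+b-a)/2}\|f\|_{C^a},\qquad0<t\leq1,\quad0\leq a\leq b.$$
We apply Duhamel's formula with $f=FF^T-I-u\otimes u$ on the interval
$[\max(t-1,0),t]$, first with $(a,b)=(0,\alpha)$ and then with
$(a,b)=(\alpha,1+\alpha/2)$. This shows that $u$ is bounded in
$C^{1+\alpha/2}$ on $[0,T^*)$. Hence $\cN$ is bounded, and \eqref{gron}
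implies $T^*=\infty$. Step 1 now gives \eqref{relax}.

By \eqref{sys2} and \eqref{energy}, $u_t$ is bounded in $H^{-2}$. The
function $t\mapsto\|\nabla u(t)\|_{H^{-3}}$ is thus Lipschitz and
square integrable, so it tends to zero. Consequently
$\|\rho_\ell*\nabla u\|_{L^\infty}\to0$ for each $\ell>0$. The H\"older
bound then gives $\|\nabla u\|_{L^\infty}\to0$, and the $L^2$ bound on
$u$ gives $\|u\|_{L^\infty}\to0$. So $\cN\to0$. By \eqref{lyap}, for
every $m$,
\begin{equation}\label{bdd}
\sup_{t\geq0}\|U\|_{H^m}^2+\int_0^\infty\cD_m\,dt<\infty.
\end{equation}

Next we show that the energy tends to zero. Let $\Pi_\lambda$ be the
Fourier projection onto frequencies of size at most $\lambda$. Test
\eqref{sys2} with $\Pi_\lambda U$. The linear coupling terms cancel,
and we get
$$\frac{d}{dt}\|\Pi_\lambda U\|^2\leq C\|U\|_{L^4}^2\|\nabla U\|
\leq C\|U\|_{L^d}\|\nabla U\|^2\leq C\cD_1,$$
with $C$ independent of $\lambda$. The middle step is Ladyzhenskaya's
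inequality for $d=2$, and follows from H\"older's and Sobolev's
inequalities for $d\geq3$. For $t\geq t_0$ we deduce
$$\|U(t)\|^2\leq\|\Pi_\lambda U(t_0)\|^2+C\int_{t_0}^\infty\cD_1
+\lambda^{-2}\cD_1(t).$$
The left side is nonincreasing in $t$, and $\liminf_{t\to\infty}\cD_1=0$.
Letting $t\to\infty$, then $\lambda\to0$, then $t_0\to\infty$, we
obtain $\|U(t)\|\to0$. Interpolation with \eqref{bdd} gives convergence
in every $H^m$.

Finally, fix an integer $m>d/2+1$, so that $\cN\leq C\|U\|_{H^m}$. By
\eqref{lyap} and a continuity argument, there is $\eta_*>0$ such that
every solution satisfies
\begin{equation}\label{trap}
\|U(t_0)\|_{H^m}\leq\eta\leq\eta_*\quad\Longrightarrow\quad
\|U(t)\|_{H^m}\leq2\eta\ \text{ for }t_0\leq t<T^*.
\end{equation}
A regular solution has $\|U(t_0)\|_{H^m}<\eta_*$ at some time $t_0$. By
continuous dependence, so do the solutions with nearby data, and
\eqref{trap} shows that they are regular. This proves Theorem
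\ref{thm3}.

\bigskip
\textbf{Step 3. Proof of Theorem \ref{thm1}.}
\bigskip

Take $k$ from \eqref{top} and $(\phi_\sigma)$ from Lemma \ref{lemess}.
Let $x_0$ be the centre of $B$. For small $r>0$ set
\begin{equation}\label{family}
\Psi_{0,\sigma}=\Psi_0\circ\phi_\sigma^r,\qquad
F_{0,\sigma}=(\nabla\Psi_{0,\sigma})^{-1}
=(\nabla\phi_\sigma^r)^{-1}\,(F_0\circ\phi_\sigma^r).
\end{equation}
The data $(u_0,F_{0,\sigma})$ are admissible and depend continuously on
$\sigma\in S^k$ in $H^\infty$. The difference $F_{0,\sigma}-F_0$ is
supported in $|x-x_0|\leq2r$, and its derivatives of order $j$ are
$O(r^{-j})$. Its $H^s$ norm is therefore $O(r^{d/2-s})$. The supremum
of $|(\nabla\phi_\sigma^r)^{-1}|$ does not depend on $r$. So we can fix
$r$ such that every $F_{0,\sigma}$ equals $F_0$ outside $B$ and
satisfies \eqref{close}.

Suppose that all these data are regular. By Theorem \ref{thm3}, their
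solutions $U_\sigma$ are global and tend to zero. With $m$ as in
\eqref{trap}, choose $\eta\leq\eta_*$ so small that
$\|U\|_{H^m}\leq2\eta$ implies $\|V\|_{L^\infty}\leq c_d$. The open
sets
$$O_n=\{\sigma\in S^k:\ \|U_\sigma(n)\|_{H^m}<\eta\},\qquad
n=1,2,\dots,$$
cover $S^k$, so $O_1,\dots,O_T$ cover it for some $T$. By \eqref{trap},
$$\|V_\sigma(T)\|_{L^\infty}\leq c_d\qquad\text{for all }\sigma\in S^k.$$

By continuous dependence, the maps $\Psi_\sigma(t)$, $0\leq t\leq T$,
form a homotopy in $\cG$. It starts at $(\Psi_{0,\sigma})$. By Lemma
\ref{lemsmall}, it ends at a family that is homotopic to a constant
one. This contradicts Lemma \ref{lemess}. Hence some
$(u_0,F_{0,\sigma})$ is singular, and Theorem \ref{thm1} is proved.

\bigskip
\textbf{Step 4. Proof of Theorem \ref{thm2}.}
\bigskip

Here we may take $k=0$. The two maps in \eqref{family} then lie in
different path components of $\cG$, so at least one of the two tensors
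is exotic. If $F_0'$ is admissible and close to $F_0$ in $L^\infty$,
the straight segment from $\Psi_0$ to $\Psi_0'$ lies in $\cG$. So being
exotic is an open condition.

Let $F_0$ be exotic. Since $\Psi(t)$ is joined to $\Psi_0$ in $\cG$,
the tensor $F(t)$ is exotic for every $t<T^*$. Lemma \ref{lemsmall}
gives $\|V(t)\|_{L^\infty}>c_d$.

Suppose that none of the three alternatives holds. Then $T^*=\infty$
and $F$ is bounded. Since $\nabla F$ is bounded on bounded time
intervals, the failure of the third alternative means that the
functions $F(t,\cdot)$ have a common modulus of continuity. Then
\eqref{relax} holds, which contradicts the lower bound on $V$.

The first alternative implies \eqref{sing} by Theorem \ref{thm3}, and
the other two imply it directly. This proves Theorem \ref{thm2}.

\section{Proof of Theorem \ref{thm4}}

\textbf{Step 1. Reduction to $\R^3$.}
\bigskip

We look for a deformation of the form $(z,Y)\mapsto(z,q(t,z)Y)$. It is
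an isometry on each sphere $\{z\}\times S^3$, so it preserves volume.
Introduce the imaginary quaternions
$$\omega=q_t\,\bar q,\qquad a_i=\partial_iq\,\bar q\quad(i=1,2,3).$$
At the point $(z,y)$ the velocity is $u=(0,\omega y)$. The stress is
$$FF^T=\sum_iW_i\otimes W_i+g^{-1},\qquad W_i=(e_i,a_iy),$$
where $g$ is the metric of $S^3$. In particular
$\tr(FF^T)=6+|a|^2$.

For a fixed imaginary quaternion $c$, the field $y\mapsto cy$ is a
Killing field on $S^3$ whose orbits are geodesics. Hence $u$ and the
$W_i$ are divergence free, $\nabla_uu=0$, and
$$2\operatorname{div}D(u)=(0,\Delta\omega\,y),\qquad
\operatorname{div}(FF^T)=\sum_i\nabla_{W_i}W_i=(0,\partial_ia_i\,y).$$
So \eqref{man} holds with $p=0$ as soon as the first of the following
equations holds:
\begin{equation}\label{red}
\omega_t=\mu\Delta\omega+\partial_ia_i,\qquad
\partial_ta_i=\partial_i\omega+[\omega,a_i].
\end{equation}
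The second follows from the definitions, and so does
\begin{equation}\label{flat}
\partial_ia_j-\partial_ja_i=[a_i,a_j].
\end{equation}

The linear part of \eqref{red} generates a contraction semigroup on
$H^m(\R^3)$, which is an algebra for $m\geq2$. So \eqref{red} has a
unique local smooth solution with $\omega(0)=0$ and
$a_i(0)=\partial_iq_0\,\bar q_0$. By \eqref{moser}, it persists while
$\omega$ and $a$ are bounded. We recover $q$ from $q_t=\omega q$. Then
$\partial_iq\,\bar q=a_i$, because both sides solve the same linear
equation in $t$.

Since $[\omega,b]$ is orthogonal to $b$, we have
\begin{equation}\label{en2}
\frac12\frac{d}{dt}\big(\|\omega\|^2+\|a\|^2\big)
+\mu\|\nabla\omega\|^2=0,\qquad\partial_t|a|\leq|\nabla\omega|.
\end{equation}
The auxiliary function $w=\mu\,\partial_ia_i-\omega$ satisfies
$$w_t=-\mu^{-1}(w+\omega)+\mu[\partial_i\omega,a_i]+[\omega,w],$$
and therefore
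\begin{equation}\label{w}
\partial_t|w|+\mu^{-1}|w|\leq\mu^{-1}|\omega|
+2\mu|\nabla\omega|\,|a|.
\end{equation}

\bigskip
\textbf{Step 2. Global Existence.}
\bigskip

Suppose that the lifespan $T^*$ is finite, and let $2\leq r<\infty$.
Maximal regularity for the heat equation gives
$$\int_0^t\|\nabla\omega\|_{L^r}^r\leq C\int_0^t\|a\|_{L^r}^r.$$
With \eqref{en2}, this yields
$\|a(t)\|_{L^r}^r\leq C+C\int_0^t\|a\|_{L^r}^r$. By Gronwall's
inequality, $a\in L^\infty(0,T^*;L^r)$ and
$\nabla\omega\in L^r(0,T^*;L^r)$.

Duhamel's formula with $r=4$ shows that $\omega$ is bounded in
$L^\infty$, and hence in $L^4$ by \eqref{en2}. Using $r=8$ in
\eqref{w}, we find that $w$, and hence $\partial_ia_i$, is bounded in
$L^4$. By \eqref{flat}, so is the curl of $a$. Thus $a$ is bounded in
$W^{1,4}\subset L^\infty$. The solution extends past $T^*$, a
contradiction.

\bigskip
\textbf{Step 3. The Stress Is Unbounded.}
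\bigskip

The degree of $q(t)$ is a nonzero integer that does not depend on $t$.
Up to sign it equals $(2\pi^2)^{-1}\int\det(a_1,a_2,a_3)\,dz$. Hence
\begin{equation}\label{deg}
\|a(t)\|_{L^3}^3\geq2\pi^2\qquad\text{for all }t\geq0.
\end{equation}

Suppose that $a$ is bounded on $[0,\infty)\times\R^3$. By \eqref{en2}
and \eqref{w}, $w$ is bounded in $L^2$. With \eqref{flat}, this shows
that $a$ is bounded in $H^1$. Summing Sobolev's inequality over unit
cubes $Q$ gives
$$\|a\|_{L^3}^3\leq C\|a\|_{H^1}^2\,\sup_Q\|a\|_{L^3(Q)}.$$
By \eqref{deg} and Rellich's theorem, there are points $z_n$ such that
a subsequence of $a(n,z_n+\cdot)$ converges, weakly in $H^1$ and
strongly in $L^3_{\rm loc}$, to a bounded field $a^*\neq0$. The limit
satisfies \eqref{flat}.

By \eqref{red},
$$\|\partial_ta\|\leq\|\nabla\omega\|
+2\|\omega\|_{L^6}\|a\|_{L^3}\leq C\|\nabla\omega\|.$$
So \eqref{en2} implies that $a(n+t)-a(n)\to0$ in $L^2$, uniformly for
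$0\leq t\leq1$. It also implies that $\omega(n+\cdot)\to0$ in
$L^2(0,1;L^6)$. Passing to the limit in the first equation of
\eqref{red}, we get $\partial_ia_i^*=0$.

We conclude with Derrick's argument \cite{Derrick}. By \eqref{flat},
$$\partial_i\Big(a_i^*\cdot a_j^*-\frac12\delta_{ij}|a^*|^2\Big)
=a_i^*\cdot[a_i^*,a_j^*]=0.$$
Multiplying by $\chi_L(z)z_j$, integrating and letting $L\to\infty$, we
obtain $\int|a^*|^2=0$. This is a contradiction. Hence $a$ is
unbounded, and so is $\tr(FF^T)=6+|a|^2$. Theorem \ref{thm4} is proved.

\end{document}
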